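# P ≠ NP ∩ coNP relative to a random oracle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bennett and Gill asked in 1981 whether P differs from NP ∩ coNP relative to a random oracle. We prove that it does, with no unproven assumption. In fact, with probability 1, UP ∩ coUP contains a BQP-immune language. A second construction shows that, with probability 1, Δ_k ≠ Σ_k ∩ Π_k at every level of the polynomial hierarchy. These separations also hold with immunity, and against nonuniform quantum circuits of subexponential size.

## 1. Introduction

Throughout, $A$ is a uniformly random oracle. We write $\Sigma_k^A,\Pi_k^A,\Delta_k^A$ for the levels of the polynomial hierarchy relative to $A$, with $\Sigma_0^A=\Pi_0^A=\mathsf P^A$. A language is *$\mathcal C$-immune* if it is infinite and has no infinite subset in $\mathcal C$.

### Previous results

Bennett and Gill [BG81] proved that $\mathsf P^A\ne\mathsf{NP}^A\ne\mathsf{coNP}^A$ with probability 1. They separated P from NP ∩ coNP relative to a random *permutation*, and asked whether a random oracle suffices. The permutation result was extended to BQP in [BBBV97].

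For random oracles, only conditional separations were known:

- The separation holds if $\mathsf{AM}\cap\mathsf{coAM}\ne\mathsf{BPP}$ (Tardos [Tar89]; see [HSS25]).
- It holds if $\mathsf{UP}\not\subseteq\mathsf{RP}$ (Ghosal, Ishai, Korb, Kushilevitz, Lou and Sahai [GIK+23]).
- It holds under hypotheses from resource-bounded measure (Hitchcock, Sekoni and Shafei [HSS25]).
- If one-way permutations exist, then $\mathsf{UP}^A\cap\mathsf{coUP}^A$ contains a $\mathsf P^A$-immune language (Istrate [Ist26]).

There was reason to expect that an assumption is necessary. Tardos [Tar89] conjectured that the two classes coincide relative to a random oracle when only oracle queries are charged. Kahn, Saks and Smyth [KSS11] and Smyth [Smy02] proved average-case statements of this kind: a function with short certificates on almost all inputs is approximated by a shallow decision tree. For PromiseBPP versus PromiseBQP, the random-oracle question is now known to be equivalent to the unrelativized one [CKT26].

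At higher levels, the hierarchy is infinite relative to a random oracle [RST15, HRST17], and $\Sigma_k^A$ contains a $\Pi_k^A$-immune language [Ist26]. Neither result separates $\Delta_k^A$ from $\Sigma_k^A\cap\Pi_k^A$. That separation is known for generic oracles when $k\ge2$ [FY96]. I know of no earlier unconditional proof for random oracles at any level.

### New results

**Theorem 1.** With probability 1, $\mathsf{UP}^A\cap\mathsf{coUP}^A$ contains a $\mathsf{BQP}^A$-immune language. In particular,
$$\mathsf P^A\ne\mathsf{NP}^A\cap\mathsf{coNP}^A.$$

This answers the question of Bennett and Gill and makes Istrate's immunity statement above unconditional. The lower bound counts only queries to $A$. It therefore refutes Tardos's conjecture about the classes, and it remains true if all machines receive a further fixed oracle, such as a PSPACE-complete one.

**Theorem 2.** With probability 1, for every $k\ge1$ there is an infinite language $L_k\in\Sigma_k^A\cap\Pi_k^A$ such that the following hold for every $B\in\Sigma_{k-1}^A$. Here $N$ is the input length.

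(a) No infinite subset of $L_k$ is decided by a bounded-error quantum machine with oracle $B$ in time $O(2^{N^{1/5}})$.

(b) $L_k$ is not decided by bounded-error quantum circuits with $B$-gates of size $O(2^{N^{1/5}})$.

In particular, $\Sigma_k^A\cap\Pi_k^A$ contains a $\Delta_k^A$-immune language for every $k$, and $\mathsf{NP}^A\cap\mathsf{coNP}^A\not\subseteq\mathsf{BQP}^A/\mathrm{poly}$.

Circuits use a fixed finite gate set together with oracle gates, and size counts wires. They may depend arbitrarily on $A$.

### Ideas and credits

The results of [KSS11, Smy02] concern one fixed input and a random oracle. We avoid them by letting the hard inputs depend on the oracle.

In both constructions the oracle marks a few points of a huge universe, and the number of marked points is almost surely bounded. Exhibiting many marked points then proves that few others exist. This is a statistical form of nondeterministic counting [Imm88, Sze88], as used by Feigenbaum and Fortnow [FF93].

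For Theorem 1, the input lists all but one of the marked points in a maximally loaded bin. This forces the remaining point to be unique. For Theorem 2, the input is a set-reconciliation sketch [MTZ03] of most of the marked points. Any sufficiently long list of marked points decodes it. Algebraic codes were combined with random oracles for a different purpose by Yamakawa and Zhandry [YZ24].

The lower bound for Theorem 2 turns correct acceptances into false positives, as in Istrate's "rare-or-wrong" principle. It also uses Aaronson's polynomial approach to direct products [Aar05]. For $k\ge2$ we prove a variant of the projection switching lemma of [RST15], by Razborov's encoding method [Raz95].

## 2. Preliminaries

Let $Q$ be a quantum algorithm making $q$ queries to the indicator function of a set $W$. Let $\alpha_Q(W)$ be its acceptance probability. Let $\omega_Q(v,W)$ be the sum, over its queries, of the probability that the query register holds $v$. Thus $\sum_v\omega_Q(v,W)\le q$. We use two standard facts.

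**Hybrid argument** [BBBV97]. For all $W,W'$,
$$|\alpha_Q(W)-\alpha_Q(W')|\le2\Big(q\sum_{v\in W\triangle W'}\omega_Q(v,W)\Big)^{1/2}.$$

**Polynomial method** [BBC+01]. Each $\omega_Q(v,\cdot)$ is a real polynomial of degree at most $2q$ in the indicator variables of $W$.

For an integer $\ell\ge1$, call $v$ *$\ell$-heavy for $(Q,W)$* if $\omega_Q(v,W)\ge1/(144q\ell)$. The following is immediate.

**Lemma 3.** At most $144q^2\ell$ points are $\ell$-heavy for $(Q,W)$. If $W\triangle W'$ has at most $\ell$ points, none of them $\ell$-heavy for $(Q,W)$, then $|\alpha_Q(W)-\alpha_Q(W')|<1/6$.

A reader interested only in deterministic machines can read "heavy" as "queried".

**Masking.** Suppose each point owns a separate block of $b$ oracle bits, and is *marked* if its block is all zero. We can generate the blocks as follows. Choose a uniform nonzero string for each point. Independently, mark each point with probability $2^{-b}$. Then replace the strings of the marked points by zero.

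Condition on the nonzero strings and on all oracle bits outside the blocks. Each oracle bit now depends on at most one mark, so an oracle query can be simulated with two queries to the marked set.

Our languages are built in stages, each with finitely many inputs. We use only sufficiently large stages.

## 3. Proof of Theorem 1

The notation in this section is local to it.

### Parameters

At stage $i$, put $r=i^4$ and $n=4^{r^2}$. Let $c$ be the least integer $c\ge n$ with
$$f(c):=c(1-1/n)^{c-1}\le1.$$
Since $f(n)>1>f(n^2)$, we have $n<c\le n^2$. Minimality gives $f(c)\ge(1-1/n)f(c-1)\ge1/2$. Also,
$$4^{-c/n}\le(1-1/n)^{c-1}\le1/n=4^{-r^2},$$
so $c\ge r^2n$. Put
$$\lambda=\Big\lfloor\frac c{rn}\Big\rfloor,\qquad m=\lambda n,\qquad J=\Big\lceil i^2\,\frac{c!}{m^c}\sum_{h=0}^c\frac{m^h}{h!}\Big\rceil.$$
Then $c/(2r)\le m\le c/r$. All these integers are computable in time polynomial in $n$.

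There are $J$ *bins*, each a copy of
$$\Omega=[n]\times[\lambda]\times\{0,1\}^n\times\{0,1\}^n.$$
The first coordinate of a point is its *cell*, and the last coordinate is its *label*. Each point of each bin owns $2n$ oracle bits, at distinct addresses computable in time $\mathrm{poly}(n)$. The point is marked if these bits are all zero.

Marks are thus independent with probability $p=4^{-n}$, and $p|\Omega|=m$.

Call the stage *good* if:

- **(G1)** No bin has more than $c$ marked points.
- **(G2)** Every bin with $c-1$ or $c$ marked points has a marked point in every cell.
- **(G3)** Some bin has exactly $c$ marked points and has a cell with exactly one marked point.

**Lemma 4.** Stage $i$ is good with probability $1-O(i^{-2})$.

*Proof.* Let $b_h$ be the probability that a given bin has exactly $h$ marked points. Since $c^2/|\Omega|$ and $cp$ tend to zero,
$$b_c=(1+o(1))e^{-m}m^c/c!.$$
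A Poisson variable of mean $m$ exceeds $c$ with probability at most $1/r$. Hence the sum in the definition of $J$ is $(1-o(1))e^m$, and
$$Jb_c=(1+o(1))\,i^2.\tag{1}$$

We have
$$\frac{b_{h+1}}{b_h}=\frac{m-hp}{(h+1)(1-p)}.$$
For $h\ge c$ this ratio is at most $m/c\le1/r$. So (G1) fails with probability at most $2Jb_c/r=O(i^{-2})$.

The same formula gives $b_{c-1}\le4rb_c$. Given that a bin has $h\ge c-1$ marked points, they form a uniform $h$-subset of $\Omega$. Some cell is then empty with probability at most
$$n(1-1/n)^{c-1}\le n/c\le r^{-2}.$$
So (G2) fails with probability at most $J(4r+1)b_c/r^2=O(i^{-2})$.

For (G3), throw $c$ independent uniform points into $\Omega$. Let $S$ count the cells that receive exactly one. Then $\mathbb ES=f(c)$, and
$$\mathbb E[S(S-1)]\le c^2(1-2/n)^{c-2}\le2f(c)^2.$$
Therefore
$$\Pr[S>0]\ge\frac{(\mathbb ES)^2}{\mathbb ES^2}\ge\frac{f(c)}{1+2f(c)}\ge\frac14.$$
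The points are distinct with probability $1-o(1)$. Hence a uniform $c$-subset has a singleton cell with probability at least $1/5$. The bins are independent, so by (1), (G3) fails with probability at most $(1-b_c/5)^J\le e^{-i^2/6}$. ∎

By Borel–Cantelli, almost surely all but finitely many stages are good.

### The language

An *instance* is a tuple $x=(1^n,j,a,T)$, where $j$ is a bin, $a$ is a cell, and $T$ is a sorted list of $c-1$ distinct points of bin $j$ outside cell $a$. The instance is *valid* if all points of $T$ are marked. Validity is decidable in $\mathsf P^A$. Define
$$K=\{(x,y):x\text{ is valid, and cell }a\text{ of bin }j\text{ has a marked point with label }y\}.$$
Inputs at stage $i$ have length between $n$ and $\mathrm{poly}(n)$.

Let $x$ be valid at a good stage. By (G1), its cell contains at most one marked point. By (G1) and (G2), it contains at least one.

A nondeterministic machine can therefore check validity, guess a point of the cell, and check that the point is marked. On a valid instance exactly one path survives. That path decides membership by comparing the label with $y$. Invalid inputs are decided deterministically, and the finitely many bad stages are handled by a table.

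Thus almost surely $K\in\mathsf{UP}^A\cap\mathsf{coUP}^A$. By (G3), $K$ is almost surely infinite.

### Immunity

Fix a clocked polynomial-time quantum oracle machine $M$. By masking, we may regard its stage-$i$ computations as making $q\le2^{n/4}$ queries to the marked set.

Let $F_i$ be the event that all of the following hold:

- stage $i$ is good;
- $M$ accepts every stage-$i$ nonmember of $K$ with probability at most $1/3$;
- $M$ accepts some stage-$i$ member of $K$ with probability at least $2/3$.

Let $E_{j,a}$ be the event that bin $j$ has exactly $c$ marked points, exactly one of them in cell $a$. If a member witnessing $F_i$ has bin $j$ and cell $a$, then $E_{j,a}$ holds.

Fix $j$ and $a$. Condition on $E_{j,a}$ and on the set $V$ of all marked points, in all bins, outside this one cell. This determines the only valid instance $x$ with bin $j$ and cell $a$. The remaining marked point $u$ is uniform among the $\lambda4^n$ points of the cell.

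Write $\alpha(y,V)$ for the acceptance probability of $M$ on $(x,y)$ when the marked set is $V$. Call $u$ *exceptional* if it is $1$-heavy for $(M(x,y),V)$ for some $y\in\{0,1\}^n$. By Lemma 3, $u$ is exceptional with probability at most $144q^22^{-n}$.

Suppose that $u$ is not exceptional and that $F_i$ is witnessed using $x$. With marked set $V\cup\{u\}$, the machine accepts the label of $u$ with probability at least $2/3$, and every other label with probability at most $1/3$. By Lemma 3, the label of $u$ is then the unique $y$ with $\alpha(y,V)>1/2$.

That $y$ is determined by $V$, whereas the label of $u$ is uniform. So this case has probability at most $2^{-n}$.

Summing over $j$ and $a$, and using $\Pr[E_{j,a}]\le b_c$ and (1), we get
$$\Pr[F_i]\le nJb_c(144q^2+1)2^{-n}=O(ni^22^{-n/2}).$$
This is summable, so almost surely only finitely many $F_i$ occur.

If $M^A$ decides an infinite subset of $K$ with bounded error, and all but finitely many stages are good, then infinitely many $F_i$ occur. There are countably many machines, so $K$ is almost surely $\mathsf{BQP}^A$-immune. This proves Theorem 1. ∎

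## 4. The language for Theorem 2

Fix $k\ge1$; implied constants may depend on $k$. Stages are now indexed by all large $n$. Put
$$m=n^4,\qquad t=m-n^3,\qquad d=2n^3,\qquad\theta=2^{-n/8}.$$

### Sketches

Let $\mathbb F$ be the field with $2^{2n}$ elements, and let $D$ consist of its first $m2^n$ nonzero elements. In deterministic polynomial time one can construct $\mathbb F$ [Sho90] and factor polynomials over it [Ber70].

For $U\subseteq D$, define
$$P_U(Z)=\prod_{u\in U}(1-uZ),\qquad\operatorname{sk}(U)=P_U\bmod Z^{2d+1}.$$
A sketch has constant term $1$. We write it as its other $2d$ coefficients, using $8n^4$ bits.

**Lemma 5** (cf. [MTZ03]). Given $s$ and a $t$-set $U'\subseteq D$, there is at most one $t$-set $U\subseteq D$ with $\operatorname{sk}(U)=s$ and $|U\setminus U'|\le d$. A polynomial-time algorithm $\operatorname{Dec}(s,U')$ finds it or reports that none exists.

*Proof.* Consider the following linear system in the coefficients of two polynomials $a,b$:
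$$sb\equiv P_{U'}a\pmod{Z^{2d+1}},\qquad\deg a,\deg b\le d,\qquad a(0)=b(0)=1.$$
If $U$ exists, then $a_0=P_{U\setminus U'}$ and $b_0=P_{U'\setminus U}$ form a solution.

Since $P_{U'}$ is invertible modulo $Z^{2d+1}$, any solution satisfies $ab_0\equiv a_0b$. Both sides have degree at most $2d$, so they are equal. Thus every solution gives $P_U=P_{U'}a/b$, which determines $U$.

The algorithm solves the system, divides, factors, and checks the resulting set. ∎

### Marked points

For each $(j,u)\in\{0,1\}^n\times D$, take a tree of height $k$ with root $(j,u)$. Nodes of height $1$ have $n$ children. Higher nodes have $w$ children, where $w$ is an integer computable in time $\mathrm{poly}(n)$ with $|w-n2^n\ln2|\le2$.

The leaves of all these trees are distinct oracle bits at polynomial-time computable addresses. The value of an internal node is the NOR of its children. By induction, "this node of height $h$ has value 1" is a $\Pi_{h-1}^A$ predicate.

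Let $p_h$ be the probability that a node of height $h$ has value $1$. Then $p_1=2^{-n}$ and $p_{h+1}=(1-p_h)^w$. For $1\le h\le k$,
$$p_h=2^{-n}\big(1+O(n^{h-1}2^{-n})\big).\tag{2}$$
Indeed, (2) for $h$ gives $\ln p_{h+1}=-wp_h(1+O(p_h))=-n\ln2+O(n^h2^{-n})$.

Let $W$ be the set of roots with value $1$, and let $W_j=\{u:(j,u)\in W\}$. Call $W$ *regular* if
$$t<|W_j|\le t+d\quad\text{for every }j.$$
Each $|W_j|$ is binomial with mean $m+o(1)$. Chernoff's bound gives
$$\Pr[W\text{ is not regular}]\le2^{n+1}e^{-n^2/4}.\tag{3}$$
So almost surely all but finitely many stages are regular.

### The language

Define
$$\Lambda(W)=\{(j,s):s=\operatorname{sk}(U)\text{ for some }t\text{-set }U\subseteq W_j\}.$$
We call $U$ a *witness* for $(j,s)$. Inputs at stage $n$ have length $N=n+8n^4$. Let $L_k$ be the union of the sets $\Lambda(W)$ over all stages.

If $W$ is regular, any two $t$-subsets $U,U'$ of $W_j$ satisfy $|U\setminus U'|\le d$. Lemma 5 therefore gives the following property.

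> **(D)** If $W$ is regular and $(j,s)\in\Lambda(W)$, then the witness is unique. It equals $\operatorname{Dec}(s,U')$ for *every* $t$-set $U'\subseteq W_j$.

**Lemma 6.** Almost surely, $L_k$ is infinite and belongs to $\Sigma_k^A\cap\Pi_k^A$.

*Proof.* Every regular stage contributes members, so $L_k$ is infinite.

On input $(j,s)$, guess a $t$-set $U'$. Check that $U'\subseteq W_j$ with a $\Pi_{k-1}^A$ oracle, and abort if not. Answer yes if $\operatorname{Dec}(s,U')$ returns a subset of $W_j$, and answer no otherwise.

At a regular stage some path does not abort. By (D), every such path answers correctly. Handling the other stages by a finite table, we see that both $L_k$ and its complement are in $\mathsf{NP}^{\Pi_{k-1}^A}=\Sigma_k^A$. ∎

## 5. A query lower bound

In this section $W$ is any random subset of $\{0,1\}^n\times D$ that contains each point $v$ independently, with probability
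$$\beta_v\in[0,\theta]\cup\{1\}.$$
Call $v$ *hidden* if $\beta_v\le\theta$. Call $W$ *rich* if it is regular and, for every $j$, contains at least $m/4$ hidden points with first coordinate $j$.

Consider a family of $q$-query quantum algorithms $Q_x$, one for each input $x=(j,s)$. Write $\alpha_x$ and $\omega_x$ for $\alpha_{Q_x}$ and $\omega_{Q_x}$.

- The family is *sound at $W$* if $\alpha_x(W)\le1/3$ for all $x\notin\Lambda(W)$.
- It *hits $j$* if $\alpha_{(j,s)}(W)\ge2/3$ for some $s$.

**Proposition 7.** Let $n$ be large and $1\le q,\ell\le2^{n/100}$. The probability that $W$ is rich, the family is sound at $W$, and it hits at least $\ell$ indices, is at most $2\cdot2^{-n\ell/24}$.

*Proof.* Throughout, heavy means $\ell$-heavy. Put $\kappa=\lceil\ell m/16\rceil$.

**Step 1: few hidden points of $W$ are heavy.** Fix inputs $x_1,\dots,x_\ell$. Let $H$ be the event that at least $\kappa$ hidden points of $W$ are each heavy for some $(Q_{x_i},W)$.

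For hidden $v$, let $z_v$ be the indicator of $v\in W$. Put
$$a_v=\frac{z_v}{\ell q}\sum_{i=1}^{\ell}\omega_{x_i}(v,W),\qquad g=\kappa!\sum_{|E|=\kappa}\ \prod_{v\in E}a_v,$$
where $E$ ranges over sets of hidden points. The $a_v$ are nonnegative and sum to at most $1$, so $0\le g\le1$. On $H$ we have
$$g\ge\kappa!\,(144q^2\ell^2)^{-\kappa}.$$
Every monomial in the multilinear expansion of $g$ in the $z_v$ has degree between $\kappa$ and $3q\kappa$.

For $\tau\in[0,1/\theta]$, let $\varphi(\tau)$ be the expectation of $g$ when each hidden $v$ has probability $\tau\beta_v$. Then $\varphi$ is a polynomial of degree at most $3q\kappa$. It is divisible by $\tau^\kappa$, and it takes values in $[0,1]$ on this interval.

A. A. Markov's inequality states that a real polynomial $P$ on an interval of length $1/\theta$ satisfies $\|P'\|_\infty\le2\theta(\deg P)^2\|P\|_\infty$. Applying it $\kappa$ times and using Taylor's theorem at $0$ gives
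$$\mathbb Eg=\varphi(1)\le(18\theta q^2\kappa^2)^\kappa/\kappa!.$$
Since $\kappa^\kappa/\kappa!\le e^\kappa$, it follows that
$$\Pr[H]\le(2592e^2\,\theta q^4\ell^2)^\kappa\le2^{-n\kappa/16}\le2^{-n^5\ell/256}.$$
There are at most $2^{9n^4\ell}$ tuples of inputs. So, except with probability $2^{-n\ell}$, the event $H$ fails for every tuple.

Let $\mathcal W$ be the collection of sets $W$ of positive probability that satisfy the event in the proposition and for which $H$ fails for every tuple. It remains to bound $\Pr[\mathcal W]$.

**Step 2: deleting points creates false positives.** Call $x$ a *false positive at $V$* if $x\notin\Lambda(V)$ and $\alpha_x(V)>1/2$.

Let $W\in\mathcal W$. Choose inputs $x_i=(j_i,s_i)$, for $1\le i\le\ell$, with distinct $j_i$ and with $\alpha_{x_i}(W)\ge2/3$. By soundness, each $x_i$ has a witness $U_i\subseteq W_{j_i}$.

The sets $\{j_i\}\times U_i$ are disjoint. Each contains at least $m/4-d\ge m/8$ hidden points. Fewer than $\ell m/16$ hidden points of $W$ are heavy for any of the $\ell$ computations. Hence at least $\ell'=\lceil\ell/2\rceil$ of these sets contain a hidden point that is heavy for none of the computations.

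Choose one such point from each of $\ell'$ of the sets, and call the resulting set $E$.

Let $\emptyset\ne E'\subseteq E$ and $V=W\setminus E'$. Choose $i$ such that $E'$ meets $\{j_i\}\times U_i$. By (D), the only witness for $x_i$ has been destroyed, so $x_i\notin\Lambda(V)$. By Lemma 3, $\alpha_{x_i}(V)>1/2$. Thus every such $V$ has a false positive. Also $|V_j|\ge t$ for every $j$, since at most one point was deleted from each $W_j$.

**Step 3: a false positive locates a deleted point.** For every set $V$ we define a list $S(V)$ that depends only on $V$.

Suppose $V$ has a false positive and every $|V_j|\ge t$. Let $x=(j,s)$ be the first false positive, and let $U'$ consist of the first $t$ elements of $V_j$. The list $S(V)$ consists of:

- the heavy points for $(Q_x,V)$;
- the points of $\{j\}\times\operatorname{Dec}(s,U')$, if decoding succeeds.

For other $V$, let $S(V)$ be empty. In all cases $|S(V)|\le\sigma:=144q^2\ell+t$.

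We claim that $S(V)$ meets $E'$ whenever $V=W\setminus E'$ is as in Step 2. Let $x$ be the first false positive at $V$.

- If $x\notin\Lambda(W)$, then $\alpha_x(W)\le1/3$ and $\alpha_x(V)>1/2$. By Lemma 3, $E'$ contains a heavy point for $(Q_x,V)$.
- If $x\in\Lambda(W)$, then by (D) the decoder returns its witness $U\subseteq W_j$. Since $x\notin\Lambda(V)$, the set $\{j\}\times U$ meets $E'$.

This proves the claim.

Consequently, each $W\in\mathcal W$ is obtained from some set $V_0$, namely $W\setminus E$, in $\ell'$ steps. Each step adds a hidden point from the list of the current set. A given $V_0$ yields at most $\sigma^{\ell'}$ sets in this way. Adding a hidden point $v$ multiplies the probability of a set by $\beta_v/(1-\beta_v)\le2\theta$. Summing over $V_0$,
$$\Pr[\mathcal W]\le(2\theta\sigma)^{\ell'}\le(2^{-n/12})^{\ell/2}.$$
Together with Step 1, this proves the proposition. ∎

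## 6. Removing the $\Sigma_{k-1}^A$ oracle

Fix a stage $n$, and fix all oracle bits other than its leaves. Let $X^h$ be the vector of values of the nodes of height $h$. We will reveal information that turns queries to $B$ into shallow decision trees in $W$, while leaving a constant fraction of $W$ hidden.

### Revealing information level by level

We construct random data $R_1,\dots,R_k$, jointly distributed with the uniform leaves. Each $R_{h+1}$ includes $R_h$, and the following hold.

- **(R1)** The leaves are determined by $R_h$ and $X^h$. Given $R_h$, the coordinates $X_v$ of $X^h$ are independent, and $\beta_v:=\Pr[X_v=1\mid R_h]$ lies in $[0,\theta]\cup\{1\}$.
- **(R2)** The random variables $\beta_v$ at height $h$ are independent and identically distributed, and $\mathbb E[\beta_v\mathbf 1_{\beta_v\le\theta}]\ge p_h/3$.

Let $R_1$ consist of the nonzero strings used in masking the nodes of height $1$. Then every $\beta_v$ equals $2^{-n}$, and both properties hold.

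Suppose $R_h$ is given, with $h<k$. For a node $y$ of height $h+1$, call the set of its children with value $1$ its *pattern*. Let $\mu_y$ be the conditional law of the pattern, and put
$$\pi_y=\mu_y(\emptyset)=\prod_{v\text{ child of }y}(1-\beta_v).$$
We treat the nodes $y$ independently.

If $\pi_y=0$ or $\pi_y>\theta^2$, sample the pattern from $\mu_y$ and reveal it.

Otherwise call $y$ *eligible*. All its children then have $\beta_v\le\theta$. Sample and reveal a *state* for $y$ from this table.

| State | Probability |
|---|---|
| $(\text{fixed},\emptyset)$ | $\pi_y/2$ |
| $(\text{fixed},P)$ with $P\ne\emptyset$ | $(1-\theta-\pi_y/2)\,\mu_y(P)/(1-\pi_y)$ |
| $(\text{live},P)$ with $P\ne\emptyset$ | $\theta\,\mu_y(P)/(1-\pi_y)$ |

In state $(\text{fixed},P)$ the pattern is $P$. In state $(\text{live},P)$, toss an unrevealed coin $X_y$ that equals $1$ with probability $\pi_y/(2\theta)\le\theta$. The pattern is $\emptyset$ if $X_y=1$, and is $P$ otherwise.

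Let $R_{h+1}$ consist of $R_h$ and everything just revealed.

**Verification of (R1).** The pattern of an eligible node is empty with probability $\pi_y/2+\theta\cdot\pi_y/(2\theta)=\pi_y$. The nonempty patterns have probabilities proportional to $\mu_y$. So the pattern has law $\mu_y$, and the leaves remain uniform. Given $R_{h+1}$, the only remaining randomness is in the independent coins of the live nodes. This gives (R1) at height $h+1$.

**Verification of (R2).** Different nodes have disjoint sets of children, so the $\beta_y$ are independent and identically distributed. From the table,
$$\mathbb E[\beta_y\mathbf 1_{\beta_y\le\theta}]=\tfrac12\mathbb E[\pi_y\mathbf 1_{\pi_y\le\theta^2}]\ge\tfrac12\big(p_{h+1}-\theta^{-2}\,\mathbb E[\pi_y^2]\big).$$
For a child $v$, property (R2) at height $h$ gives
$$\mathbb E[(1-\beta_v)^2]=1-p_h-\mathbb E[\beta_v(1-\beta_v)]\le1-p_h-(1-\theta)p_h/3\le1-1.3p_h.$$
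By independence and (2),
$$\theta^{-2}\,\mathbb E[\pi_y^2]\le2^{n/4}e^{-1.3wp_h}=O(2^{-1.05n})=o(p_{h+1}).$$
This proves (R2) at height $h+1$.

Given $R_k$, the set $W$ has a distribution of the kind treated in Section 5. Unconditionally, by (R1) and (R2), the number of hidden points of $W$ with first coordinate $j$ is binomial with mean at least $(1-o(1))m/3$. Chernoff's bound and (3) give
$$\Pr[W\text{ is not rich}]\le e^{-\Omega(n^2)}.\tag{4}$$

### A switching lemma

Below, a decision tree in $X^h$ may depend on $R_h$. It must be correct on every value of $X^h$ that has positive probability given $R_h$.

**Lemma 8.** Fix $R_h$, with $h<k$. Let $F$ be a DNF in $X^h$ of width at most $r$, where $r\le1/(40\theta)$. With conditional probability at least $1-2^{-r}$ over $R_{h+1}$, the function $F$ has a decision tree of depth at most $r$ in $X^{h+1}$.

*Proof.* Condition on the patterns of the ineligible nodes and substitute them into $F$. Delete terms that contain contradictory literals.

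Let $\rho$ be the list of states of the eligible nodes. View it as a restriction on their children. Children outside $P$ receive $0$. Children in $P$ receive $1$ if the node is fixed, and $*$ if it is live. All stars below a live node $y$ have the common value $1-X_y$.

Define a decision tree by repeating the following. Select the first term not falsified by the current restriction. If there is none, output $0$. If the term has no starred variable, output $1$. Otherwise query $X_y$ for every $y$ that has a starred child in the term, and assign all stars below those nodes. This tree computes $F$ and never queries a node twice.

*Encoding.* Suppose the tree has a path with at least $r$ queries. Take the first such path, and let $y_1,\dots,y_r$ be its first $r$ queries. Let $C_1,\dots,C_g$ be the successive terms that caused them.

If the term $C$ caused the query $y_i$, let $N_i$ be the set of starred children of $y_i$ that occur negated in $C$. Change the state of $y_i$ from $(\text{live},P_i)$ to $(\text{fixed},P_i\setminus N_i)$. This satisfies all starred literals of $C$ below $y_i$. Call the resulting list of states $\rho'$.

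For each $i$, also record:

- the position in $C$ of one child of $y_i$;
- the set of positions in $C$ of the elements of $N_i$;
- the answer to the query $y_i$ on the path;
- whether $y_i$ is the last of the $r$ queries that $C$ caused.

*Decoding.* We show that $\rho'$ and the record determine $\rho$. Suppose we have recovered the original states and the answers for the queries caused by $C_1,\dots,C_{b-1}$. In $\rho'$, overwrite the children of those nodes by their values on the path.

The resulting restriction extends the one under which the tree selected $C_b$. So all terms before $C_b$ are falsified. Each literal of $C_b$ that was starred at that moment is now satisfied or still starred. Hence $C_b$ is the first term that is not falsified, and we can identify it.

The record now gives the nodes $y_i$ queried because of $C_b$, their sets $N_i$, and their answers. We recover $P_i$ as $(P_i\setminus N_i)\cup N_i$ and continue.

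*Probabilities.* For an eligible node and $N\subseteq P$, we have $\mu_y(P)\le(2\theta)^{|N|}\mu_y(P\setminus N)$. The table gives $\Pr[(\text{live},P)]\le2\theta\mu_y(P)$. It also gives $\Pr[(\text{fixed},P')]\ge\mu_y(P')/2$ for every $P'$, including $\emptyset$. Therefore
$$\Pr[\rho]\le\Pr[\rho']\prod_{i=1}^r4\theta(2\theta)^{|N_i|}.$$
For each fixed record, the map $\rho\mapsto\rho'$ is injective. Summing over records, the probability of a path with at least $r$ queries is at most
$$\big(4r\cdot4\theta\,(1+2\theta)^r\big)^r\le(20r\theta)^r\le2^{-r}.\qquad∎$$

## 7. Proof of Theorem 2

Fix a definition of a language $B\in\Sigma_{k-1}^A$:
$$z\in B\iff\exists y_1\forall y_2\cdots\ M^A(z,y_1,\dots,y_{k-1})=1.$$
Here $M$ is a clocked polynomial-time machine, and there are $k-1$ polynomially bounded quantifiers.

Put $T=2^{\lceil n^{0.9}\rceil}$. Since $N=n+8n^4$, every bound $O(2^{N^{1/5}})$ is eventually smaller than $T$. Choose $r=T^{O(1)}$, with $r\ge n$, so that for strings $z$ of length at most $T$:

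- $M$ makes at most $r$ queries;
- there are at most $2^{r/2}$ tuples $(z,y_1,\dots,y_b)$ in total, over $0\le b\le k-1$.

For large $n$ we have $r\le1/(40\theta)$.

**Claim.** Except with probability $2^{-r/2}$ over $R_k$, every predicate "$z\in B$" with $|z|\le T$ has a decision tree of depth at most $r$ in $W$.

*Proof.* Given $R_1$, each oracle bit depends on at most one coordinate of $X^1$. So each predicate $M^A(z,y_1,\dots,y_{k-1})$ has a depth-$r$ tree in $X^1$.

An OR of depth-$r$ trees is a DNF of width $r$, and an AND of such trees is the negation of one. Lemma 8 therefore absorbs the innermost remaining quantifier each time we pass from $X^h$ to $X^{h+1}$. After $k-1$ steps we have trees in $X^k$, which is the indicator vector of $W$.

We apply the lemma at most once per tuple, so a union bound proves the claim. ∎

Fix $R_k$ as in the claim. Consider a quantum machine of running time at most $T$, or a circuit of size at most $T$, with oracle $B$. Replace each query to $B$ by a reversible evaluation of its decision tree. This gives a family of algorithms $Q_x$ that make
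$$q\le2rT\le2^{n/100}$$
queries to $W$ and have the same acceptance probabilities. Proposition 7 applies conditionally on $R_k$.

**(a)** Fix a clocked machine and take $\ell=1$. By the claim, (4) and Proposition 7, the probability that the machine is sound at stage $n$ and hits some index is at most
$$2^{-r/2}+e^{-\Omega(n^2)}+2\cdot2^{-n/24}.$$
This is summable, so almost surely it happens at only finitely many stages. A machine that decides an infinite subset of $L_k$ is sound at every stage and hits an index at infinitely many stages. So almost surely this machine does not decide such a subset.

**(b)** For large $n$ there are at most $2^{T^2}$ circuits of size at most $T$. Take $\ell=T^2\le2^{n/100}$. A circuit that is correct at a regular stage is sound and hits all $2^n\ge\ell$ indices.

The exceptional events in the claim and in (4) do not depend on the circuit. So the probability that some circuit of size at most $T$ is correct at stage $n$ is at most
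$$2^{-r/2}+e^{-\Omega(n^2)}+2^{T^2}\cdot2\cdot2^{-nT^2/24}.$$
This is also summable. Almost surely, at every sufficiently large stage, no such circuit is correct.

There are countably many values of $k$, definitions of $B$, and machines. Intersecting these probability-one events with those of Lemma 6 proves Theorem 2. ∎

## 8. Concluding remarks

Both theorems concern worst-case hardness, so they are consistent with the average-case simulations of [KSS11, Smy02]. In particular, unlike the conditional examples of [Ist26], our languages are not tally languages.

The language $K$ of Theorem 1 is almost surely sparse, and so has small circuits. The language $L_1$ of Theorem 2 has no small circuits, and by (D) it lies in $\mathsf{UP}^A\cap\mathsf{coNP}^A$. We leave open whether $\mathsf{UP}^A\cap\mathsf{coUP}^A\not\subseteq\mathsf P^A/\mathrm{poly}$ can be proved unconditionally.
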